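\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[NLS with spatially homogeneous noise]{Invariant measures for the damped nonlinear Schr\"odinger equation on the line with spatially homogeneous noise}
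\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing Schr\"odinger equation on the real line with an arbitrary odd power, a linear damping and a translation invariant Gaussian forcing of arbitrary size. Such a forcing supplies infinite energy in every time interval. We prove global existence and pathwise uniqueness in a class of smooth functions of logarithmic growth. For every positive damping we construct a translation invariant stationary measure, and we bound the stationary measures of the periodic problems uniformly in the period. For large damping the invariant measure is unique. Damping and noise may also vanish, and we then obtain global well-posedness of the non-integrable equation for stationary Gaussian initial data.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the stochastic nonlinear Schr\"odinger equation
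\begin{equation}\label{eq}
du=\bigl[iu_{xx}-i|u|^{p-1}u-\beta u\bigr]\,dt+dW,\qquad t>0,\quad x\in\R .
\end{equation}
The power $p\ge3$ is odd, $\beta\ge0$ is a damping coefficient, and $W$ is a Wiener process whose law is invariant under translations in $x$.

Equations of this kind model an extended wave field which is stirred uniformly in space. In wave turbulence they are posed on a torus whose period tends to infinity, and rigorous work concerns weakly nonlinear regimes, see \cite{DK,GH}. We ask whether the limit of infinite period exists for fixed values of all the parameters. That is, does \eqref{eq} define a Markov process, and does this process have a stationary state?

Invariant measures are known in several settings of finite energy. Debussche and Odasso \cite{DO} treat a bounded interval, and Brze\'zniak, Ferrario and Zanella \cite{BFZ1} treat compact surfaces and planar domains. Kim \cite{Kim} and Ekren, Kukavica and Ziane \cite{EKZ} work on $\R^d$ with a square integrable noise, and uniqueness results in that setting are in \cite{BFZ2,NP}. For the Ginzburg--Landau equation on the line, Eckmann and Hairer \cite{EH} consider a noise which is damped at infinity, and Rougemont \cite{Ro} a homogeneous one. Both papers depend on parabolic smoothing.

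Without smoothing, even the deterministic Cauchy problem is delicate. Dodson, Soffer and Spencer \cite{DSS} discuss it for bounded data. Duerinckx \cite{Du} raises it for homogeneous random data and solves it in the presence of a small diffusion. Global well-posedness in spaces of bounded functions was proved recently for $p=3$ by Kotani, Wang, Xu and Zhang \cite{KWXZ} and by Klaus \cite{Kl}, using complete integrability. For unbounded data, Bourgain \cite{Bo} ($p=3$) and Bringmann and Staffilani \cite{BS} ($p\le5$) construct the flow almost surely with respect to the Gibbs measure, whose invariance provides the a priori bounds. It is pointed out in \cite{BS} that no deterministic result seems to be known for data of logarithmic growth.

Our aim is to answer both questions for all $p$, all $\beta>0$ and a noise of any size. Here there is neither an integrable structure nor an explicit invariant measure. To our knowledge, well-posedness is new for every $p$ when the noise is present, and also for $\beta=0$, $W=0$ with data of logarithmic growth.

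There are two difficulties. First, waves of frequency $N$ have speed $2N$, so local energy estimates lose derivatives. Second, on $[-R,R]$ Gronwall's inequality amplifies errors by $\exp((\log R)^C)$, so uniqueness requires high frequencies to be smaller than any power. We estimate the energy in a window of length $N^{1+\delta}$ together with the frequencies above $N$. The main point is that the energy of the low frequencies moves more slowly than a wave of high frequency. The wave therefore crosses each concentration of energy only once, and it is hardly accelerated.

Several tools are borrowed. The passage from large windows to small ones goes back to Fritz and Dobrushin \cite{FD}. The crossing is measured by an interaction functional of the type used in \cite{CGT,PV}, in which we replace one mass density by a truncated energy density as in the $I$-method \cite{CKSTT}. The invariant measure comes from the Krylov--Bogoliubov argument for sequentially Feller semigroups, due to Maslowski and Seidler \cite{MS} and applied to Schr\"odinger equations in \cite{BFZ1}. Its uniqueness uses the multiscale scheme of \cite{vDK}.

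Sections \ref{s2} and \ref{s3} contain the assumptions and the results. The a priori estimates are proved in Section \ref{s4}. We deal with pathwise uniqueness in Section \ref{s5} and with existence in Section \ref{s6}. Invariant measures are the subject of Sections \ref{s7} and \ref{s8}. A normal form identity is placed in Appendix \ref{app}.

\section{Mathematical setting and assumptions}\label{s2}

We write $\|\cdot\|$ for the norm of $L^2(\R)$ and $D=-i\partial_x$. The spectrum of a function is the support of its Fourier transform. The space $C^\infty=C^\infty(\R)$ carries the topology of locally uniform convergence of all derivatives.

A \emph{cut-off} is a compactly supported function $g:\R\to[0,1]$ with $\|g^{(k)}\|_\infty\le(C_0k^2)^k$ for $k\ge1$, where $C_0$ is a large absolute constant. We fix an even cut-off $\chi$ which equals $1$ on $[-1,1]$ and is supported in $[-\frac32,\frac32]$. Every cut-off satisfies $|\hat g(\xi)|\lesssim|\supp g|\,e^{-c|\xi|^{1/2}}$. Hence
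\begin{equation}\label{tail}
\|\one_{|D|\ge M+\mu}(gf)\|\le\|\one_{|D|\ge M}f\|+C|\supp g|\,e^{-c\sqrt\mu}\|f\| .
\end{equation}
The same decay holds for derivatives of $g$ and for $g$ multiplied by a polynomial.

\subsection{Assumptions on the nonlinear term}

\begin{assumption}\label{A1}
$F(u)=|u|^{p-1}u$, where $p\ge3$ is an odd integer.
\end{assumption}

The derivative of $F$ is $F'(b)h=\frac{p+1}2|b|^{p-1}h+\frac{p-1}2|b|^{p-3}b^2\bar h$. We set
\[
e(u)=|u_x|^2+\tfrac2{p+1}|u|^{p+1},\qquad Q(u)=2\re\bigl(i\bar u_x(u_{xx}-F(u))\bigr).
\]
For a real test function $q$ let $X_q(u)=-(qu_x)_x+qF(u)$. The derivative of $u\mapsto\int q\,e(u)$ in the direction $h$ is $2\re\int\overline{X_q(u)}\,h$, and
\begin{equation}\label{flux}
2\re\int\overline{X_q(u)}\;i(u_{xx}-F(u))=-\int q_xQ(u).
\end{equation}

\subsection{Assumptions on the stochastic term}

\begin{assumption}\label{A2}
Let $\nu$ be a finite measure on an interval $[-\xi_0,\xi_0]$. Let $Z$ be a complex Gaussian white noise on $\R_+\times\R$ with control measure $dt\,\nu(d\xi)$ and augmented filtration $(\F_t)$. We set
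\[
W(t,x)=\int_0^t\!\!\int e^{ix\xi}\,Z(ds,d\xi).
\]
\end{assumption}

For $1\le\ell<\infty$, the $\ell$-periodic noise $W^\ell$ is obtained by rounding $\xi$ towards zero to a point of $(2\pi/\ell)\Z$. We put $W^\infty=W$. Each $W^\ell$ satisfies Assumption \ref{A2} with the same $\xi_0$ and the same total mass. Moreover $W^\ell\to W$ in probability in $C([0,T];C^\infty)$.

The \emph{$\ell$-periodic problem} is \eqref{eq} with noise $W^\ell$ and smooth $\ell$-periodic data. It is classical that it has a unique global smooth solution: $H^1$ is an algebra, It\^o's formula bounds the mass and the energy, and higher regularity persists.

\subsection{The phase space}
For $s,K\ge1$ let
\[
[u]_s=\sup_{k\ge0,\;x\in\R}\frac{|\partial^ku(x)|^{1/(k+1)}}{\bigl((k+1)\log(e+|x|)\bigr)^{s}},\qquad
\K_{s,K}=\{u\in C^\infty:[u]_s\le K\},\qquad \X=\bigcup_{s,K}\K_{s,K}.
\]
Each $\K_{s,K}$ is compact in $C^\infty$. The space $\X$ contains the analytic quasi-periodic functions. It also contains almost every sample of a centred stationary Gaussian field whose spectral measure integrates $e^{|\xi|^a}$ for some $a>0$. Indeed, the $k$-th derivative of such a field has variance $O((C(k+1))^{2k/a})$, and one applies the Borel--Cantelli lemma over $k$ and over unit intervals.

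\section{Statement of the main results}\label{s3}

Assumptions \ref{A1} and \ref{A2} are in force throughout.

\begin{definition}
A \emph{solution} of \eqref{eq} is an adapted process with paths in $C([0,\infty);C^\infty)$ which satisfies \eqref{eq} in integral form. We require that on each bounded time interval almost every path stays in some set $\K_{s,K}$, which may depend on the path.
\end{definition}

\begin{theorem}\label{T1}
Let $\beta\ge0$.
\begin{itemize}
\item[i)] For every $u_0\in\X$ there is a unique solution of \eqref{eq} with $u(0)=u_0$.
\item[ii)] For all $s,K$ there are $s',c,C>0$ such that for $u_0\in\K_{s,K}$ and $n\ge1$
\begin{equation}\label{main}
\Prob\Bigl(\sup_{(T-1)_+\le t\le T}[u(t)]_{s'}>n\Bigr)\le Ce^{-n^c}.
\end{equation}
Only $C$ may depend on $T$, and it does not if $\beta>0$. The same bound holds for the periodic problems, uniformly in $\ell$.
\item[iii)] Let $\ell_m\in[1,\infty]$ tend to infinity. Let $u^m_0\in\K_{s,K}$ converge to $u_0$ in $C^\infty$, and let $u_0^m$ be $\ell_m$-periodic if $\ell_m<\infty$. Then the solutions with data $u_0^m$ and noise $W^{\ell_m}$ converge to $u$ in probability in $C([0,T];C^\infty)$.
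\end{itemize}
\end{theorem}

The choice $\beta=0$, $\nu=0$ and time reversal give the following.

\begin{corollary}
For every odd $p\ge3$, the equation $iu_t+u_{xx}=|u|^{p-1}u$ has a global flow on $\X$. In particular it has almost surely a unique global solution for the stationary Gaussian data described in Section \ref{s2}.
\end{corollary}

The solutions define a Markov semigroup $P_t\phi(u_0)=\mathbb E\,\phi(u(t))$ on $\X$. An invariant measure is a probability measure on $\X$, or on the smooth periodic functions in the periodic case, which is preserved by the semigroup.

\begin{theorem}\label{T2}
Let $\beta>0$.
\begin{itemize}
\item[i)] Equation \eqref{eq} has an invariant measure which is also translation invariant. So does each periodic problem.
\item[ii)] There are $s_0,c>0$ depending only on $p$, and $C$ independent of $\ell\in[1,\infty]$, such that every invariant measure satisfies $\pi([u]_{s_0}>n)\le Ce^{-n^c}$.
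\item[iii)] The invariant measures of the periodic problems form a tight family in $C^\infty$. All their limit points as $\ell\to\infty$ are invariant for \eqref{eq}.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T3}
There is $c_p>0$ with the following property. Suppose that $\beta>0$ and
\begin{equation}\label{large}
\xi_0^2\le\beta,\qquad\nu(\R)\le c_p\,\beta^{(p+1)/(p-1)}.
\end{equation}
Then any two solutions satisfy $u(t)-u'(t)\to0$ in probability in $C^\infty$ as $t\to\infty$. The invariant measure is unique, and it is the weak limit of the law of every solution. It is also the weak limit, as $\ell\to\infty$, of the periodic invariant measures.
\end{theorem}

\begin{remark}
Pathwise uniqueness is asserted within $\X$. The Gibbs measures of \cite{Bo,BS} live on rough functions and are not covered. We do not know whether the invariant measure is unique without \eqref{large}.
\end{remark}

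\section{A priori estimates}\label{s4}

\subsection{Statement of the estimate at one scale}
In this section $u$ is a solution of \eqref{eq} or of a periodic problem. Given $\delta,\gamma>0$, $\varepsilon\in[0,1]$ and a dyadic number $N$, we set
\[
R_N=N^{1+\delta},\quad E_N=N^{1+2\delta},\quad\tau_N=N^{2\gamma},\quad N^\sharp=N^{1+2\gamma},\quad\theta_N=e^{-N^\gamma}+\varepsilon N^{-p-2}.
\]
We say that $H_N(t_*,y)$ holds if for all $t\in[(t_*-\tau_N)_+,t_*]$
\begin{equation}\label{H}
\int_{|x-y|\le R_N}e(u(t))\le E_N,\qquad
\Bigl\|\one_{|D|\ge N^\sharp}\Bigl(\chi\bigl(\tfrac{\cdot-y}{R_N}\bigr)u(t)\Bigr)\Bigr\|\le\theta_N .
\end{equation}
The corresponding condition on the data is
\begin{equation}\label{Dn}
\int_{|x-y|\le 2R_N}e(u_0)\le N^{1+3\delta/2},\qquad
\Bigl\|\one_{|D|\ge N/2}\Bigl(\chi\bigl(\tfrac{\cdot-y}{R_{2N}}\bigr)u_0\Bigr)\Bigr\|\le\theta_N/N .
\end{equation}

\begin{proposition}\label{step}
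There are $\delta,\gamma_0>0$, depending only on $p$, with the following property. Let $\gamma\le\gamma_0$ and $N\ge N_0$, where $N_0$ depends on $p,\gamma,\beta$ and on upper bounds for $\xi_0$ and $\nu(\R)$. Let $t_0=(t_*-\tau_{2N})_+$. Assume \eqref{Dn} if $t_0=0$, and assume $t_*\le\tau_N$ if $\beta=0$. Then there is an event $\Omega_N(t_*,y)\in\F_{t_*}$ with
\[
\Prob\bigl(\Omega_N(t_*,y)\mid\F_{t_0}\bigr)\le e^{-N^\gamma},
\]
outside which the validity of $H_{N'}(t_*,y)$ for all $N'\ge2N$ implies $H_N(t_*,y)$.
\end{proposition}

\subsection{Proof of Proposition \ref{step}}
We take $y=0$ and write $R,E,\tau,\theta$ for $R_N,E_N,\tau_N,\theta_N$. Let
\[
\kappa=\frac4{p+3},\qquad\eta=\frac\kappa{4p}.
\]
In exponents, $C$ depends only on $p$. We take $\delta$ much smaller than $\eta$, and $\gamma_0=\delta/(10p)$. A term is \emph{negligible} if it is $O(\exp(-N^{1/3}))$ in the norm under consideration. The letter $\psi$ stands for various functions $N\psi_1(N\cdot)$ with $\psi_1\ge0$ bounded and rapidly decreasing.

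A weight $\omega>0$ is \emph{tempered} if $\omega(x+x')\lesssim\langle Nx'\rangle^4\omega(x)$. Then $\psi*\omega\lesssim\omega$. Moreover, a multiplier $m(D)$ with $|m^{(k)}|\lesssim_kN^{-k}$ is bounded on $L^2(\omega^{\pm1})$. Indeed, its norm between two intervals of length $1/N$ at distance $d$ decreases rapidly in $Nd$.

The event $\Omega_N$ is the union of the exceptional events met in Steps 1, 4 and 6.

\smallskip\emph{Step 1: first bounds.}
Let $\zeta(t)=\int_{t_0}^te^{-N(t-t')}dW(t')$. This homogeneous Gaussian field is independent of $\F_{t_0}$, has spectrum in $[-\xi_0,\xi_0]$ and has variance $O(1/N)$. Outside an event of probability $\exp(-N^{1/4})$,
\[
|\partial^k\zeta(t,x)|\le N^{-1/3}(1+|x|/R),\qquad k\le3,\quad t\in[t_0,t_*],\quad x\in\R.
\]
The product of $\zeta$ with any of the cut-offs below is then negligible at frequencies above $N/2$. The function $v=u-\zeta$ solves
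\[
v_t=iv_{xx}-\beta v-iF(u)+f,\qquad f=i\zeta_{xx}+(N-\beta)\zeta .
\]

Let $g$ be a cut-off supported in $|x|\le R_{4N}$. By \eqref{tail} and the hypothesis, $\|\one_{|D|\ge2N'^\sharp}(gu)\|\lesssim\theta_{N'}$ for all $N'\ge4N$. Summing over $N'$, we obtain
\begin{equation}\label{first}
\|gu\|_{H^1}^2\lesssim E,\qquad\|gu\|_{H^2}\lesssim N^\sharp E^{1/2},\qquad\|\one_{|D|\ge CN^\sharp}\partial_x(gu)\|\lesssim N^\sharp\theta ,
\end{equation}
and the same holds for $gv$. On $|x|\le2R$, integrating the derivative of $|u|^{(p+3)/2}$ gives $|u|^{(p+3)/2}\lesssim E$. Therefore
\begin{equation}\label{sup}
|u|^{p-1}\lesssim N^{2-\kappa}\qquad\text{for }|x|\le2R .
\end{equation}

\smallskip\emph{Step 2: the iteration.}
Let $K_0=K_0(p)\ge8p$ be large, $n_1=\lceil3(2p+7)/\delta\rceil+1$ and $n=n_1+\lceil N^\gamma\rceil$. Put $M_*=K_0^{2n_1}N+2N$ and $\mu=pM_*$, and define
\begin{align*}
M_j&=K_0^{2j}N,&\sigma_j&=\max(N^{3-j\delta/3},N^{-2p-4})&&(0\le j\le n_1),\\
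M_j&=M_{n_1}+(j-n_1)\mu,&\sigma_j&=(N^{-p-2}e^{n_1-j}+\theta/4)^2&&(n_1<j\le n).
\end{align*}
Note that $\sigma_{n_1-1}=N^{-2p-4}$, $\theta^2\lesssim\sigma_j$ and $\sigma_{j-1}\lesssim N^{\delta/3}\sigma_j$.

For $j=0,\frac12,1,\dots,n$ choose cut-offs $\chi_j$ with $\|\chi_j^{(k)}\|_\infty\le(Ck^2N^\gamma/R)^k$. We require that they are supported in $|x|\le2R$, that they equal $1$ on $|x|\le3R/2$, and that $\chi_j=1$ within distance $2$ of $\supp\chi_{j+1/2}$. Let $J_j=[(t_*-\tau_{2N}+jN^{\gamma/2})_+,t_*]$. Then $J_n$ contains $[(t_*-\tau)_+,t_*]$.

Let $\mathsf P_j$ be the multiplier with symbol $\vartheta((|\xi|-M_j)/N)$, where $\vartheta$ increases smoothly from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$. Fix an even function $\varphi=N\varphi_1(N\cdot)$, where $\varphi_1\simeq\langle x\rangle^{-4}$ has spectrum in $[-1,1]$. Define
\[
w_j=\mathsf P_j(\chi_jv),\qquad b=\chi_0v-w_0,\qquad\Theta=1+\varphi*e(b),\qquad\rho=N^\gamma\|w_0\|_\infty+N^{-1/3}.
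\]
The weight $\Theta$ is tempered. Since $b$ has spectrum in $[-2N,2N]$,
\[
|b|^{p+1}+|b_x|^2+N^{-2}|b_{xx}|^2\lesssim\Theta\lesssim NE .
\]
The kernel of $1-\mathsf P_j$ is bounded by $N^\gamma\psi$. Hence $\|w_j\|_\infty\lesssim\rho\lesssim N^\gamma(E/N)^{1/2}\le N^{2\delta}$.

The function $\rho$ is small on average. By \eqref{first} and \eqref{sup}, $\partial_x(\chi_0v)$ solves the linear Schr\"odinger equation with a source of size $O(N^{2-\kappa}E^{1/2})$ in $L^2$. On time intervals of length $N^{\kappa-2}$, the Strichartz estimate bounds its $L^4_tL_x^\infty$ norm by $CE^{1/2}$. Since $\|w_0\|_\infty\lesssim N^{-1}\|\partial_x(\chi_0v)\|_\infty$, summation gives $\int_{J_0}\|w_0\|^2_\infty\lesssim\tau N^{2\delta-\kappa/2}$. Thus
\begin{equation}\label{rho}
\int_{J_0}\rho^{p-1}dt\lesssim N^{C\delta-\kappa/2}\le N^{-(p+1)\eta}.
\end{equation}
We shall also use the tempered weights $\mathfrak u=\Theta^{1/(p+1)}+N^{2\delta}$ and $\omega=\mathfrak u^{p-1}$. They satisfy
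\begin{equation}\label{omega}
|\chi_0u|+|w_j|\lesssim\mathfrak u,\qquad\omega\lesssim N^{-8\delta}\Theta+N^{C\delta},
\end{equation}
the second bound by Young's inequality.

Let $A_j=\sup_{J_j}\|w_j\|^2$ and $S_j=\int_{J_j}\!\int\Theta|w_j|^2$. We prove by induction that
\begin{equation}\label{ind}
A_j+N^{-\eta/2}S_j\le\sigma_j .
\end{equation}
This holds for $j=0$ because $A_0\lesssim E/N^2$. Let $j\ge1$ and write $w=w_j$, $w'=w_{j-1}$ and $\mathsf P=\mathsf P_j$. Since $M_j\ge M_{j-1}+2N$, we have $w=\mathsf P(\chi_jw')$ up to a negligible term. Put
\[
u^\flat=\chi_{j-1}u-w',\qquad\varrho=\sup_{J_{j-1}}\|\mathsf P(\chi_jF(u^\flat))\|.
\]
Then
\begin{equation}\label{weq}
w_t=iw_{xx}-\beta w+h_1+h_2,\qquad h_1=-i\mathsf P\bigl(\chi_j(F(u^\flat+w')-F(u^\flat))\bigr),
\end{equation}
where $h_2=\mathsf P\bigl(-i\chi_jF(u^\flat)-i[\partial_x^2,\chi_j]v+\chi_jf\bigr)$. In the commutator we may replace $v$ by $w'$ with negligible error. By \eqref{first}, $\|w'_x\|\lesssim N^\sharp(\|w'\|+\theta)$. Hence on $J_{j-1}$
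\begin{equation}\label{hh}
\|h_1\|_{L^2(1/\omega)}\lesssim\|w'\|_{L^2(\omega)},\qquad\|h_2\|\lesssim N^{3\gamma-\delta}\sigma_{j-1}^{1/2}+\varrho .
\end{equation}

\smallskip\emph{Step 3: estimate of $A_j$.}
Write $F'(b)h=V_1h+V_2\bar h$, so that $V_1$ is real. The equation for $v$ gives $|b_t|\lesssim N\Theta^{1/2}+N^{2-\kappa}\mathfrak u$. By \eqref{sup}, $|b|^{p-2}\lesssim N^{1-\kappa/2}\Theta^{1/2}$. The functions $V_i$ have spectrum in $[-CN,CN]$. It follows that
\begin{equation}\label{V}
|V_i|\lesssim\min(\Theta,N^{2-\kappa}),\qquad N|\partial_xV_i|+|\partial_x^2V_i|+|\partial_tV_i|\lesssim N^{2-\kappa/2}\Theta .
\end{equation}
In particular $|[\mathsf P,V_i]h|\lesssim N^{\gamma-\kappa/2}\Theta\,(\psi*|h|)$ for every function $h$.

On $\supp\chi_j$ we have $u^\flat-b=\zeta+w_0-w'=O(\rho)$. There,
\[
|F(u^\flat+w')-F(u^\flat)-F'(b)w'|\lesssim(\rho|b|^{p-2}+\rho^{p-1})|w'|\lesssim\omega_1|w'|,
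\]
where $\omega_1=N^{-\eta}\Theta+N^{p\eta}\rho^{p-1}$ is tempered. Thus, up to a negligible term,
\[
h_1=-i(V_1w+V_2\bar w)+h_3,\qquad\|h_3\|_{L^2(1/\omega_1)}\lesssim\|w'\|_{L^2(\omega_1)} .
\]
We apply Lemma \ref{NF} with $M=N$. By \eqref{V}, the modified mass satisfies $\M\simeq\|w\|^2$ and, up to a negligible term,
\[
\M'+2\beta\M\lesssim\int\omega_1|w'|^2+\|w'\|\,\|h_2\| .
\]
By \eqref{rho}, $\int_{J_{j-1}}\!\int\omega_1|w'|^2\lesssim N^{-\eta}(S_{j-1}+A_{j-1})\lesssim N^{-\eta/2}\sigma_{j-1}$.

Integrate from the left endpoint of $J_{j-1}$ to $t\in J_j$. If this endpoint is $0$, then $\|w(0)\|\lesssim\theta/N$ by \eqref{Dn}. Otherwise $\beta>0$, and the initial term is multiplied by at most $\exp(-2\beta N^{\gamma/2})$. In both cases \eqref{hh} and $5\gamma\le\delta/2$ yield
\begin{equation}\label{Aest}
A_j\lesssim N^{-\delta/2}\sigma_{j-1}+N\varrho^2 .
\end{equation}

\smallskip\emph{Step 4: estimate of $S_j$.}
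Let $k=\min(j,n_1)$ and set
\[
\tilde\chi=\chi_{k-1/2},\qquad\tilde M=K_0M_{k-1},\qquad\Pi=\chi(D/\tilde M),\qquad U=\chi_0u,\qquad B=\Pi U.
\]
Then $\tilde M\simeq N$ and $M_j\ge K_0\tilde M$. On $\supp\tilde\chi$,
\[
dB=\bigl[i(B_{xx}-F(B))-\beta B-iG+O(N^{-100})\bigr]dt+\Pi(\chi_0dW),\qquad G=\Pi F(U)-F(B).
\]
Let $z=\partial_x^{-1}w$, $m=\im(\bar zw)$ and $\Phi(x)=\int_{-\infty}^x\varphi$. The interaction functional is
\[
I=\int\Psi m=\int q\,e(B),\qquad\Psi=\Phi*(\tilde\chi e(B)),\qquad q(x')=\tilde\chi(x')\int\Phi(x-x')m(x)\,dx .
\]
We have $0\le\Psi\lesssim E$, $|q|+N^{-1}|q_x|\lesssim N^{-1}\|w\|^2$ and $|I|\lesssim N^{2\delta}\|w\|^2$. The function $w$ is $C^1$ in time. The local conservation of momentum for $z$ gives, with $h=h_1+h_2$,
\begin{equation}\label{dI}
dI=\Bigl[2\!\int\!\Psi_x|w|^2-\tfrac12\!\int\!\Psi_{xxx}|z|^2-2\beta I+\!\int\!\Psi\im\bigl(\overline{\partial_x^{-1}h}\,w+\bar zh\bigr)\Bigr]dt+\int q\,de(B).
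\end{equation}
By \eqref{hh}, the term containing $h$ is $\lesssim N^{2\delta}\bigl(\int\omega|w'|^2+\|w'\|\,\|h_2\|\bigr)$, up to a negligible error. We expand the last term of \eqref{dI} by It\^o's formula and \eqref{flux}.

(a) \emph{The flux.} We have $|Q(B)|\lesssim|B_x|(|B_{xx}|+|B|^p)$. We use Bernstein's inequality and \eqref{sup}, and we commute $\tilde\chi$ with the convolution. This gives
\[
\varphi*(\tilde\chi|Q(B)|)\le C\tilde M(\Psi_x+N^{2\delta}).
\]
Moreover $|\Psi_{xxx}|\le CN^2\Psi_x$, and for the tempered weight $\omega_2=\Psi_x+N^{2\delta}$ we have $\|z\|_{L^2(\omega_2)}\le CM_j^{-1}\|w\|_{L^2(\omega_2)}$. These three constants do not depend on $K_0$. The part of $q_x$ containing $\tilde\chi_x$ contributes $O(N^{\delta+\gamma}\|w\|^2)$. So for $K_0$ large
\[
\Bigl|\int q_xQ(B)\Bigr|+\Bigl|\int\Psi_{xxx}|z|^2\Bigr|\le\int\Psi_x|w|^2+O(N^{2\delta}\|w\|^2).
\]

(b) \emph{The source $G$.} Write $U=U^\flat+r$ with $r=\mathsf P_{k-1}U$. Then $|r|\lesssim\mathfrak u$, and $r=w_{k-1}+O(N^{-100})$ within distance $1$ of $\supp\tilde\chi$. The spectrum of $U^\flat$ lies in $|\xi|\le2M_{k-1}\le\tilde M/(4p)$. So $\Pi F(U^\flat)=F(U^\flat)$ and $B=U^\flat+\Pi r$. Taylor's formula gives $G=G_1+G_2$ with
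\[
G_1=\Pi(F'(U^\flat)r)-F'(U^\flat)\Pi r,\qquad|G_1|\lesssim\mathfrak u^{p-1}\psi*|r|,\qquad|G_2|\lesssim\mathfrak u^{p-2}\psi*|r|^2 .
\]
The Fourier transform of $G_1$ vanishes on $|\xi|\le\tilde M/2$. Up to $\|w\|^2$ times a negligible term, $q$ has spectrum in $[-2N,2N]$, so that $X_q(U^\flat)$ is orthogonal to $G_1$. Furthermore
\[
|X_q(B)|\lesssim N\|w\|^2\mathfrak u,\qquad|X_q(B)-X_q(U^\flat)|\lesssim N\|w\|^2\,\psi*|r|,
\]
and both functions vanish outside $\supp\tilde\chi$. We pair the first with $G_2$ and the second with $G_1$, and obtain
\[
\Bigl|\int\overline{X_q(B)}\,G\Bigr|\lesssim N\|w\|^2\Bigl(\int\omega|w_{k-1}|^2+N^{-10}\Bigr).
\]
If $j\le n_1$, then $w_{k-1}=w'$, and we use $N\|w\|^2\lesssim E/N=N^{2\delta}$. If $j>n_1$, then \eqref{ind} for $n_1-1$ gives $\iint\omega|w_{k-1}|^2\le N^{-1}$. In both cases the integral over $J_{j-1}$ is $\lesssim N^{2\delta}\iint\omega|w'|^2+\sigma_{j-1}$.

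(c) \emph{Damping and noise.} The damping term and the It\^o correction are $O(\|q\|_\infty E)=O(N^{2\delta}\|w\|^2)$. The quadratic variation of the martingale has density
\[
\lesssim\Bigl(\|q\|_\infty\int_{|x|\le2R}(|B_x|+|B|^p)\Bigr)^2\lesssim N^{4\delta}\|w\|^4 .
\]
Multiply its integrand by the indicator of $\{\|w(t)\|^2\le4\sigma_{j-1},\ \int_{|x|\le2R}e(u(t))\le E_{2N}\}$. This does not change it on the event under consideration. By the exponential martingale inequality, the modified martingale stays below $N^{4\delta}\sigma_{j-1}$ in modulus, except on an event of conditional probability $2\exp(-cN^{4\delta}/\tau)$.

It remains to compare $\Theta$ with $\Psi_x$. Since $b=(1-\mathsf P_0)(B-\chi_0\zeta)$, we have $\Theta\lesssim1+\varphi*e(B)$. Hence $\Theta\lesssim1+\Psi_x$ within distance $1$ of $\supp\chi_j$. Outside this set the $L^2$ norm of $w$ is $O(N^{-10}\sigma_{j-1}^{1/2})$. Integrating \eqref{dI} over $J_{j-1}$ and using \eqref{omega}, we conclude that
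\[
S_j\lesssim N^{-6\delta}S_{j-1}+N^{C\delta}(\sigma_{j-1}+\varrho^2).
\]
Together with \eqref{Aest}, and since $(C+1)\delta\le\eta/2$, this gives
\begin{equation}\label{rec}
A_j+N^{-\eta/2}S_j\lesssim N^{-\delta/2}\sigma_{j-1}+N\varrho^2 .
\end{equation}

\smallskip\emph{Step 5: estimate of $\varrho$.}
Up to a negligible term, $u^\flat$ has spectrum in $|\xi|\le M_{j-1}+N$. Only the frequencies of $F(u^\flat)$ above $M_j-N$ matter in $\varrho$. If $j\le n_1$ there are none, and $\varrho$ is negligible.

Let $j>n_1$. Split $u^\flat$ into the part $f_-$ with $|\xi|<M_*$ and the parts $f_i$ with $M_*+i\mu\le|\xi|<M_*+(i+1)\mu$, where $0\le i\le j-n_1-2$. By \eqref{tail} and the induction hypothesis,
\[
\|f_i\|\lesssim N^{-p-2}e^{-i}+\theta,\qquad\|f_i\|_\infty\le N\|f_i\|,\qquad\|f_-\|_\infty\le N .
\]
Expand $F(u^\flat)$ into $O(N^{p\gamma})$ products. A product with at most one factor $f_i$ has frequencies at most $M_{j-1}+N+(p-1)M_*\le M_j-N$. Any other product contributes only if the sum of its indices $i$ is at least $j-n_1-p-1$. Its $L^2$ norm is then $\lesssim N^{p-1}N^{-p-2}\sigma_j^{1/2}$.

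Hence $\varrho\lesssim N^{-2}\sigma_j^{1/2}$ for every $j$, and \eqref{rec} proves \eqref{ind}. For $j=n$ we get $\|w_n\|\le\theta/2$ on $J_n$. Since $M_n\lesssim N^{1+\gamma}$, the second bound in \eqref{H} follows from \eqref{tail}.

\smallskip\emph{Step 6: the energy.}
Let $\mathcal E=\int\chi(x/R)e(u)$. We use It\^o's formula, \eqref{flux}, \eqref{first}, \eqref{sup} and H\"older's inequality with $R=N^{-\delta}E$. They give
\[
d\mathcal E\le\bigl[-2\beta\mathcal E+CE(N^{2\gamma-\delta}+N^{-2\delta/(p+1)})\bigr]dt+d\mathsf m,\qquad d\langle\mathsf m\rangle\lesssim E^2N^{-2\delta/(p+1)}dt .
\]
We modify $\mathsf m$ by the energy indicator as in (c). Then $|\mathsf m|\le E/8$ except on an event of conditional probability $2\exp(-cN^{2\delta/(p+1)}/\tau)$. The drift contributes $o(E)$. For $t\ge(t_*-\tau)_+$ so does the initial term, by \eqref{Dn} if $t_0=0$ and by the damping otherwise. This proves the first bound in \eqref{H}. The conditional probabilities of the $O(N^\gamma)$ exceptional events add up to at most $e^{-N^\gamma}$. \qed

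\subsection{Uniform estimates}

\begin{corollary}\label{cor}
The bound
\begin{equation}\label{allN}
\Prob\bigl(H_N(t_*,y)\text{ fails for some }N\ge N_*\bigr)\le Ce^{-N_*^\gamma}
\end{equation}
holds in each of the following cases.
\begin{itemize}
\item[a)] $u_0\in\K_{s,K}$, $\gamma=\min(\gamma_0,\frac1{2s+5})$, $\varepsilon=0$ and $N_*\ge C(K\log^s(e+|y|))^C$. If $\beta=0$ we also require $N_*^{2\gamma}\ge t_*$.
\item[b)] $\beta>0$, $\gamma=\gamma_0$, $\varepsilon>0$, $N_*\ge N_0$, and $t_*$ is large in terms of $u_0,\varepsilon,y$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\varepsilon>0$. Almost every path is smooth and periodic or stays in some $\K_{s,K}$. So $H_N$ holds almost surely for all large $N$. If $H_N$ fails for some $N\ge N_*$, then $\Omega_N$ occurs for the largest such $N$. It thus suffices to check \eqref{Dn} where it is needed.

In case b) it is needed only when $\tau_{2N}\ge t_*$, and it holds for all large $N$.

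In case a) put $K'=K\log^s(e+|y|)$. The $k$-th derivative of the truncated datum in \eqref{Dn} is at most $(CK'(k+1)^{s+2}\log^sN)^{k+1}$. The cases $k=0,1$ give the energy bound. The choice $k\simeq N^{1/(2s+4)}$ gives the frequency bound with $\varepsilon=0$. Hence \eqref{allN} holds for every $\varepsilon>0$, and we let $\varepsilon\downarrow0$.
\end{proof}

Suppose that \eqref{H} holds at time $t$ with $\varepsilon=0$ for all $N\ge N_*$. Apply \eqref{tail} to $\chi(\cdot-y)u(t)$. For $|x-y|\le1$ we obtain
\begin{equation}\label{gev}
|\partial^ku(t,x)|\le(CN_*^2)^{k+1}+\sum_{N\ge N_*}(CN^2)^{k+1}e^{-N^\gamma}\le\bigl(CN_*^2(k+1)^{2/\gamma}\bigr)^{k+1}.
\end{equation}
Now take $N_*\simeq n^{1/2}\log^{C'}(e+|y|)$ with $C'$ large, and sum \eqref{allN} over $y\in\Z$. This proves \eqref{main} for the periodic problems and for every solution of \eqref{eq}.

\section{Pathwise uniqueness}\label{s5}

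The difference $z=u-u'$ of two solutions satisfies
\begin{equation}\label{lin}
z_t=iz_{xx}-\beta z-i(a_1z+a_2\bar z),
\end{equation}
where $a_1h+a_2\bar h=\int_0^1F'(u'+rz)h\,dr$ and $a_1$ is real. For bounded $a=(a_1,a_2)$ let $U_a(t,t')$ be the propagator of \eqref{lin} on $L^2$.

Fix an integer $A\ge5$. For a large integer $L$ let $\mu=L^A$, $\Lambda=\mu^{12}$ and $\Pi=\chi(D/\Lambda)$. We work on a time interval of length at most $2L$. We call $a$ \emph{$L$-regular} if it is supported in a space interval of length $\Lambda^5$ and
\[
\|a\|_\infty\le L^{1/4},\qquad\|\one_{|D|>\mu}a(t)\|_{H^1}\le e^{-L^2}.
\]
In this case $\|U_a\|\le\exp(CL^{5/4})$.

\begin{lemma}\label{loc}
Let $a$ be $L$-regular and let $Y,Y'\subset\R$ be at distance at least $\Lambda^2$. Then
\[
\|\one_YU_a\Pi\one_{Y'}\|\le e^{-L^2/2},\qquad\|\one_{|D|\le3\Lambda/4}U_a(1-\Pi)\|\le e^{-L^2/2}.
\]
\end{lemma}

\begin{proof}
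Replace $a$ by $\one_{|D|\le\mu}a$, and truncate the Dyson series of $U_a$ at order $L^2$. The error is at most $\exp(CL^{5/4}-L^2)$. Each remaining term changes $|\xi|$ by at most $L^2\mu<\Lambda/4$. This proves the second bound.

For the first bound, all frequencies stay below $2\Lambda$. So the first free propagator is $e^{it\partial_x^2}\Pi$, and the others may be replaced by $e^{it\partial_x^2}\chi(D/2\Lambda)$. The $k$-th derivatives of these symbols are at most $(C\Lambda Lk^2)^k$. Their kernels are therefore $O\bigl(\Lambda\exp(-c(|x|/\Lambda L)^{1/2})\bigr)$. Restricting the kernels to $|x|\le\Lambda L^7$ causes a total error $O(e^{-cL^3})$. The resulting operator moves supports by at most $(L^2+1)\Lambda L^7<\Lambda^2$.
\end{proof}

Let $Y$ be an interval of length at most $\Lambda^5$. We call $u$ \emph{$L$-tame} on $Y$ if the following holds on the $1$-neighbourhood of $Y$, for all cut-offs $g$ supported there:
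\[
|u|^{p-1}\le L^{2/9},\qquad\|\one_{|D|>\mu/(2p)}(gu(t))\|_{H^3}\le e^{-2L^2}.
\]
If $u,u'$ are $L$-tame on $Y$, the coefficients of \eqref{lin} become $L$-regular after multiplication by any cut-off supported in $Y$. This follows from \eqref{tail}, since they are polynomials of degree $p-1$.

Suppose that $a$ is $L$-regular, and that on the support of a cut-off $g$ the function $z$ solves \eqref{lin} and is a difference of $L$-tame functions. Then $gz$ solves \eqref{lin} with the source $h=-i[\partial_x^2,g]z$. This source is supported in $\supp g_x$, and $\|h\|\le L^C$, $\|(1-\Pi)h\|\le e^{-L^2}$. Duhamel's formula and Lemma \ref{loc} give
\begin{equation}\label{rep}
\bigl\|gz(t)-U_a(t,t')(gz(t'))\bigr\|_{L^2(\operatorname{dist}(x,\supp g_x)\ge\Lambda^2)}\le e^{-L^2/3}.
\end{equation}

\begin{proposition}\label{uniq}
Let $u,u'\in C([0,T];C^\infty)$ take values in $\K_{s,K}$ and solve \eqref{eq} with the same datum and the same path $W$. Then $u=u'$.
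\end{proposition}

\begin{proof}
Take $A>3s+7$. The bounds on derivatives of order $L^3$ show that $u$ and $u'$ are $L$-tame on $|x|\le2\Lambda^3$ for large $L$. Multiply the coefficients by $\chi(x/\Lambda^3)$ and take $g=\chi(2x/\Lambda^3)$. Since $z(0)=0$, \eqref{rep} gives $\|z(t)\|_{L^2(|x|\le L)}\le e^{-L^2/3}$. Let $L\to\infty$.
\end{proof}

\section{Existence of a solution and sequential Feller property}\label{s6}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\mathcal G_{T,s,K}$ be the set of pairs $(u_0,W)\in C^\infty\times C([0,T];C^\infty)$ for which \eqref{eq} has a solution on $[0,T]$ with values in $\K_{s,K}$. For such solutions the functions $u-W$ are equicontinuous in time, by the equation. The Arzel\`a--Ascoli theorem and Proposition \ref{uniq} show that $\mathcal G_{T,s,K}$ is closed and that the solution map is continuous on it.

Let $u_0\in\K_{s,K}$, and let $u_0^\ell$ be the $\ell$-periodisation of $\chi(4x/\ell)u_0$. These functions lie in $\K_{s+2,CK}$ and converge to $u_0$. By \eqref{main} there is $s'$ such that
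\[
\inf_\ell\Prob\bigl((u_0^\ell,W^\ell)\in\mathcal G_{T,s',n}\bigr)\to1\qquad(n\to\infty).
\]
The sets $\mathcal G_{T,s',n}$ are closed, so the same holds for $(u_0,W)$. Thus a solution exists almost surely. It is adapted because the solution map is Borel for every $T$, and it is unique by Proposition \ref{uniq}. This proves i).

Part ii) was shown in Section \ref{s4}. Part iii) follows from ii) and the continuity of the solution map on $\mathcal G_{T,s',n}$.
\end{proof}

The Borel solution map has the flow property by Proposition \ref{uniq}, and $W$ has independent increments. Hence $(P_t)$ is a Markov semigroup. Theorem \ref{T1}\,iii) and the compactness of $\K_{s,K}$ give the following.

\begin{corollary}\label{feller}
Let $\phi$ be bounded and continuous on $C^\infty$. Then $P_t\phi$ is continuous on each $\K_{s,K}$. If $P_t^\ell$ denotes the periodic semigroup, then $P^\ell_t\phi-P_t\phi\to0$ as $\ell\to\infty$, uniformly on the $\ell$-periodic elements of $\K_{s,K}$.
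\end{corollary}

\section{Existence of an invariant measure}\label{s7}

\begin{proof}[Proof of Theorem \ref{T2}]
Suppose that $\pi_m\to\pi$ weakly on $C^\infty$, and that for some $s$ we have $\sup_m\pi_m(\K_{s,n}^c)\to0$ as $n\to\infty$. Then $\pi(\X)=1$. By Corollary \ref{feller} and Tietze's theorem, $P_t\phi$ agrees on $\K_{s,n}$ with a continuous function bounded by $\|\phi\|_\infty$. Therefore
\begin{equation}\label{pass}
\int P_t\phi\,d\pi_m\to\int P_t\phi\,d\pi .
\end{equation}

i) Let $\pi_m$ be the average over $t\in[0,m]$ of the laws of the solution starting from $0$. These measures are translation invariant. By \eqref{main}, a subsequence satisfies the hypotheses above. Since $|\int(P_t\phi-\phi)\,d\pi_m|\le2t\|\phi\|_\infty/m$, its limit is invariant. The periodic case is identical.

ii) Let $\pi$ be invariant. Integrate \eqref{allN}, case b), with respect to $\pi(du_0)$ and let $t_*\to\infty$. By Fatou's lemma, the set where the inequalities \eqref{H} fail for some $N\ge N_*$ has measure at most $C\exp(-N_*^{\gamma_0})$. Let $\varepsilon\downarrow0$, and conclude by \eqref{gev} and summation over $y\in\Z$.

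iii) Tightness follows from ii). By Corollary \ref{feller} and \eqref{pass}, we can pass to the limit in $\int P_t^\ell\phi\,d\pi_\ell=\int\phi\,d\pi_\ell$.
\end{proof}

\section{Uniqueness of the invariant measure with large damping}\label{s8}

The substitution $u(t,x)=\beta^{1/(p-1)}\tilde u(\beta t,\beta^{1/2}x)$ reduces \eqref{large} to $\beta=1$, $\xi_0\le1$ and $\nu(\R)\le c_p\le1$. We keep the notation of Section \ref{s5}, with $\gamma=\gamma_0$ and $A=\lceil4/\gamma_0\rceil$. However weak the noise is, the coefficients of \eqref{lin} may be large in some places. We first show that contraction can be tested locally.

\begin{lemma}\label{glue}
Let $a$ and all the products $a^y=\chi((\cdot-y)/\Lambda^3)a$ be $L$-regular on $[0,L]$. Suppose that $\|a_2(t)-a_2(t')\|_\infty\le\mu^4|t-t'|^{1/3}$. Then
\[
\|U_a(L,0)\|\le C\bigl(e^{-L}+\max_y\|U_{a^y}(L,0)\|\bigr),
\]
where $y$ ranges over the integers within distance $3\Lambda^2$ of $\supp a$.
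\end{lemma}

\begin{proof}
Let $\|f\|=1$ and $w=(1-\chi(3D/\Lambda))U_a(t,0)(1-\Pi)f$. By Lemma \ref{loc}, $w$ equals $U_a(1-\Pi)f$ and solves \eqref{lin}, both up to $O(Le^{-L^2/2})$. Let $V_2$ be the mollification in time of $\one_{|D|\le\mu}a_2$ at the scale $\mu^{-18}$. Then
\[
\|V_2-a_2\|_\infty\lesssim L^{-2},\qquad\|\partial_tV_2\|_\infty\lesssim\mu^{19},\qquad\|\partial_x^kV_2\|_\infty\lesssim\mu^{k+1}.
\]
Lemma \ref{NF} with $V_1=a_1$ and $M=\Lambda/3$ gives $\M\simeq\|w\|^2$ and $\M'+2\M\lesssim L^{-2}\M+e^{-L^2/2}$. Hence $\|U_a(1-\Pi)\|\lesssim e^{-L}$.

Next cover the $\Lambda^2$-neighbourhood of $\supp a$ by $O(\Lambda^3)$ disjoint intervals $Y_y$ of length $\Lambda^2$ with integer centres $y$. Let $Y_\infty$ be the rest of the line. By Duhamel's formula and Lemma \ref{loc}, up to errors $O(e^{-L^2/3})$,
\[
U_a\Pi\one_{Y_y}=\one_{|x-y|\le2\Lambda^2}\,U_{a^y}\Pi\one_{Y_y},\qquad U_a\Pi\one_{Y_\infty}=U_0\Pi\one_{Y_\infty}.
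\]
The sets $\{|x-y|\le2\Lambda^2\}$ have bounded overlap, and $\|U_0(L,0)\|=e^{-L}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $a$ be the coefficients in \eqref{lin} for two solutions $u,u'$. Let $L_0$ be a large integer and $L_{k+1}=\lfloor L_k^{1/2}\rfloor L_k$. Write $\Lambda_k=L_k^{12A}$ and $\chi_{k,y}=\chi((\cdot-y)/\Lambda_k^3)$. We use the levels $k\le\bar k$, for an arbitrary fixed $\bar k$, and we take $\varepsilon=\exp(-L_{\bar k}^3)$. All times below are large.

\smallskip\emph{Step 1: bad boxes.}
A box of level $k$ is a set
\[
\mathsf Q_k(t,y)=[t-L_k,t+L_k]\times[y-5\Lambda_k^3,y+5\Lambda_k^3],\qquad y\in\Z.
\]
Its \emph{sites} are its points in $(t+\Z)\times\Z$. The \emph{children} of $\mathsf Q_{k+1}(t,y)$ are the boxes $\mathsf Q_k(t+iL_k,y')$ with $0\le i<L_{k+1}/L_k$ and $|y'-y|\le2\Lambda_{k+1}^3$. A box of level $k$ is \emph{bad} if one of the following happens.
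\begin{itemize}
\item For $u$ or $u'$, an event $\Omega_N$ with $L_k^{1/20}\le N\le L_k$ occurs at one of its sites.
\item $|W(t_1,x)-W(t_2,x)|>L_k|t_1-t_2|^{1/3}$ at two of its points with $|t_1-t_2|\le1$.
\item $k=0$, and $\sum_{i\le2}|\partial^i(W(\cdot)-W(t-L_0))|>e^{-L_0}$ somewhere in the box.
\item $k\ge1$, and it has two bad children whose central times differ by at least $3L_{k-1}$.
\end{itemize}
Badness of $\mathsf Q_k(t,y)$ is $\F_{t+L_k}$-measurable. We claim that
\begin{equation}\label{bad}
\Prob\bigl(\mathsf Q_k(t,y)\text{ is bad}\mid\F_{t-2L_k}\bigr)\le L_k^{-300A}.
\end{equation}
The first two events have conditional probability at most $L_k^C\exp(-L_k^{\gamma/20})$. The third is as unlikely as we wish if $c_p$ is small in terms of $L_0$. A box has $O(L_{k-1}^{54A+1})$ children. By induction and successive conditioning, the fourth event has conditional probability $O(L_{k-1}^{108A+2-600A})=o(L_k^{-300A})$. This proves \eqref{bad}. Neither $L_0$ nor $c_p$ depends on $\bar k$.

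\smallskip\emph{Step 2: contraction.}
Call a box of level $k$ \emph{controlled} if $H_N$ holds for $u$ and $u'$ at all its sites for all $N>L_k$. If a controlled box is not bad, Proposition \ref{step} extends this to all $N\ge L_k^{1/20}$. In particular its children are controlled.

In that case $u,u'$ are also $L$-tame on $|x-y|\le\frac92\Lambda_k^3$, for $L=L_k$ and, if $k\ge1$, for $L=L_{k-1}$. Indeed, the pointwise bound is \eqref{sup} with $N\simeq L^{1/10}$. The frequency bound follows from \eqref{tail}, a partition of unity at unit scale, and $H_N$ for $N\ge L^{3/\gamma}$. By the equation and the bound on $W$, the H\"older condition of Lemma \ref{glue} holds there too.

We claim that for a controlled box which is not bad,
\begin{equation}\label{contr}
\|U_{ga}(t+L_k,t)\|\le e^{-\alpha_kL_k},\qquad\alpha_0=\tfrac34,\quad\alpha_{k+1}=\alpha_k-CL_k^{-1/4}\ge\tfrac12 .
\end{equation}
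Here $g$ is $\chi_{k,y}$ times any finite product of functions $\chi_{k',y'}$ with distinct levels $k'>k$. All such products are cut-offs, by Leibniz's rule.

Let $k=0$, $L=L_0$ and $\Lambda=\Lambda_0$. The function $v=u-W+W(t-L)$ solves \eqref{lin} with coefficients $(|u|^{p-1},0)$ and a source $O(Le^{-L})$. Multiply these coefficients by $\chi((\cdot-y)/3\Lambda^3)$. Their propagator has norm exactly $e^{-r}$ over a time $r$. The proof of \eqref{rep}, with the cut-off $\chi((\cdot-y)/2\Lambda^3)$, gives
\[
\|u(t')\|_{L^2(|x-y|\le7\Lambda^3/4)}\le L^Ce^{-L},\qquad t\le t'\le t+L .
\]
Since $|u_x|\le L^C$, we get $|u|\le e^{-L/3}$ on $\supp g$. The same holds for $u'$, and \eqref{contr} follows.

At level $k+1$, divide $[t,t+L_{k+1}]$ into intervals of length $L_k$. At most three of them correspond to a bad child. On these the propagator has norm at most $\exp(CL_k^{5/4})$. On each of the others, Lemma \ref{glue} and the induction hypothesis bound it by $Ce^{-\alpha_kL_k}$. Multiplying these bounds proves \eqref{contr}.

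\smallskip\emph{Step 3: conclusion.}
Let $L=L_{\bar k}$ and let $T$ be large. By Corollary \ref{cor}\,b) and \eqref{bad}, the box $\mathsf Q_{\bar k}(T-L,0)$ is controlled and not bad with probability at least $1-2L^{-300A}$. On this event, \eqref{rep} and \eqref{contr} yield
\[
\|u(T)-u'(T)\|_{L^2(|x|\le L)}\le L^Ce^{-L/2}.
\]
As $\bar k$ is arbitrary, $u(T)-u'(T)\to0$ in probability in $L^2_{\rm loc}$. By \eqref{main} the convergence holds in $C^\infty$, and $P_T\phi(u_0)-P_T\phi(u_0')\to0$ for every bounded continuous $\phi$. Integrating in $u_0'$ against an invariant measure $\pi$ gives $P_T\phi(u_0)\to\int\phi\,d\pi$. So $\pi$ is unique. The last assertion follows from Theorem \ref{T2}\,iii).
\end{proof}

\appendix
\section{A normal form identity}\label{app}

\begin{lemma}\label{NF}
Let $V_1$ be real and bounded, and let $V_2,\partial_tV_2,\partial_xV_2,\partial_x^2V_2$ be bounded. Let $w\in C_tL^2_x$ have spectrum in $|\xi|\ge M$ and solve
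\[
w_t=iw_{xx}-\beta w+k,\qquad k=-i(V_1w+V_2\bar w)+h,\qquad h\in L^1_tL^2_x .
\]
Let $\T$ be the multiplier with symbol $\xi^{-2}(1-\chi(2\xi/M))$, and set $\M=\|w\|^2+\re\int V_2\bar w\,\T\bar w$. Then
\[
\M'+2\beta\M=\re\int\Bigl[2\bar wh+(\partial_tV_2-i\partial_x^2V_2)\bar w\,\T\bar w-2i(\partial_xV_2)\bar w\,\T\bar w_x+V_2(\bar k\,\T\bar w+\bar w\,\T\bar k)\Bigr].
\]
\end{lemma}

\begin{proof}
By approximation we may assume that $w$ is smooth. Put $Y=\int V_2\bar w^2$. Since $V_1$ is real,
\[
\tfrac d{dt}\|w\|^2+2\beta\|w\|^2=2\im Y+2\re\int\bar wh .
\]
We have $\T\bar w_{xx}=-\bar w$. After two integrations by parts, the contribution of $iw_{xx}$ to the derivative of $\int V_2\bar w\,\T\bar w$ is
\[
2iY-i\int\bar w\bigl((\partial_x^2V_2)\T\bar w+2(\partial_xV_2)\T\bar w_x\bigr).
\]
The real part of $2iY$ cancels $2\im Y$. The remaining terms are those in the statement.
\end{proof}

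\end{document}
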